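\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\title[Invariant measures for DS II]{Invariant measures for the periodic Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Davey--Stewartson II equation on a flat two-dimensional torus. Its Hamiltonian is indefinite and gives no Gibbs measure. In the defocusing case we construct, for every real $s>2$, an invariant probability measure equivalent to the Gaussian measure with covariance $(1-\Delta)^{-s}$. In the focusing case we obtain the same result at small mass, and quasi-invariance at any mass for as long as solutions exist. The proof takes to two dimensions the almost invariance method that Kenig, Nahmod, Pavlovi\'c, Staffilani and Visciglia used for complex valued mKdV.
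\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The results in brief}
Let $\T^2=\C/\Lambda$ be any flat torus and let $\Box=\partial_1^2-\partial_2^2$. The Davey--Stewartson II equation (DS II) is
\begin{equation}\label{DS}
\partial_tq=i\Box q+\NN(q),\qquad \NN(q)=-2i\nu\,q\,\Box\Delta^{-1}|q|^2,\qquad q(t,x)\in\C,
\end{equation}
where $\Delta^{-1}$ vanishes on constants. It is defocusing for $\nu=1$ and focusing for $\nu=-1$. This mass-critical equation is an integrable two-dimensional extension of cubic NLS. It conserves the mass $\int|q|^2$ and the Hamiltonian
\[
\int |\partial_1q|^2-|\partial_2q|^2+\nu|q|^2\Box\Delta^{-1}|q|^2 .
\]
The quadratic part of the Hamiltonian has no sign, so the Gibbs construction of Bourgain \cite{B94,B96} does not apply.

Complex valued mKdV has the same defect. Kenig, Nahmod, Pavlovi\'c, Staffilani and Visciglia \cite{KNPSV} get around it by building weighted Gaussian measures on other, coercive, conservation laws. These laws are broken by Fourier truncation. The heart of \cite{KNPSV} is the proof that the error tends to zero, because the divergent pairings of Gaussian variables cancel by symmetry.

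We use this idea to show that DS II has invariant measures equivalent to Gaussian ones. There are two new obstacles. First, the classical conserved quantities of DS II have quadratic parts $\sum n^j|\hat q(n)|^2$, with $n=n_1+in_2$, and none is coercive except the mass. We use instead the areas of the ovals of the Floquet spectrum. Second, in two dimensions the density itself contains divergent pairings. We show that they cancel.

\subsection{The deterministic result}
For $\sigma>2$ let $X^\sigma$ be the closure of the trigonometric polynomials in the norm $\|q\|_\sigma=\sup_n\jb n^\sigma|\hat q(n)|$. The equation is locally well-posed in $X^\sigma$ (Lemma \ref{local}), and we write $\Phi(t)$ for its flow.

\begin{thm}\label{det}
Let $\sigma>2$. There is $m_0>0$ with the following property. If $\nu=1$, or if $\nu=-1$ and $\|q_0\|_{L^2}\le m_0$, then the solution with datum $q_0\in X^\sigma$ is global and $\sup_t\|\Phi(t)q_0\|_\sigma\le C(\|q_0\|_\sigma)$.
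\end{thm}

This statement is auxiliary. It identifies the set on which our measures live, and we prove it for lack of a reference. On $\R^2$, large defocusing solutions were treated by Perry \cite{P} and by Nachman, Regev and Tataru \cite{NRT}, while focusing solutions can blow up \cite{Oz}. For the local theory on tori see Godet \cite{Go} and Liu and Zheng \cite{LZ}.

The Floquet spectrum behind the proof is studied in \cite{Kr,Ta,Sch,GS}. In particular, the use of its weak continuity and its asymptotics for $L^2$ potentials goes back to Schmidt \cite{Sch}. We also borrow the maximal function estimate of \cite{NRT}, the similarity principle \cite{V}, the Lyapunov--Schmidt treatment of spectral gaps (see \cite{DM}), and the description of actions by contour integrals \cite{FM}.

\subsection{The probabilistic result}
Let $(g_n)$ be independent complex Gaussian variables with $\mathbb E|g_n|^2=1$, and let $\mu_s$ be the law of
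\[
\sum_n\jb n^{-s}g_ne^{in\cdot x}.
\]
For $\sigma<s$ this measure is carried by $X^\sigma$ and charges every nonempty open subset of it. Let $\Sigma_R\subset X^\sigma$ be the set of data whose solution is global with $\sup_t\|\Phi(t)q\|_\sigma<R$, and put $\Sigma=\bigcup_R\Sigma_R$. By Theorem \ref{det}, $\Sigma=X^\sigma$ if $\nu=1$, and $\Sigma$ contains all data of small mass if $\nu=-1$. Our main result is the following.

\begin{thm}\label{main}
Let $s>2$ and $\nu=\pm1$, and let $\sigma\in(2,s)$ be sufficiently close to $s$.
\begin{enumerate}
\item[(i)] There is a probability measure $\rho$ on $\Sigma$ that is invariant under every $\Phi(t)$ and equivalent to $\mu_s|_\Sigma$. Its density belongs to $L^p(\mu_s)$ for all $p<\infty$. In the defocusing case $\rho$ is equivalent to $\mu_s$.
\item[(ii)] For $R>0$ and $0<\theta<1$ there is $C$ such that, for all Borel sets $A$,
\[
\sup_{t\in\R}\mu_s\{q\in\Sigma_R:\Phi(t)q\in A\}\le C\mu_s(A)^\theta .
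\]
\item[(iii)] For either sign and with no restriction on the mass, if $\Phi(t)$ is defined on a Borel set $A\subset X^\sigma$, then $\mu_s(\Phi(t)A)=0$ if and only if $\mu_s(A)=0$.
\end{enumerate}
\end{thm}

We add some comments.
\begin{enumerate}
\item By Poincar\'e's theorem, $\mu_s$-almost every defocusing solution is recurrent in $X^\sigma$. Different values of $s$ give mutually singular invariant measures.
\item As far as we know, neither an invariant measure of this type nor quasi-invariance of $\mu_s$ had been obtained for DS II, for any $s$ or any size of data.
\item We do not treat $s\le2$, where samples of $\mu_s$ no longer belong to $H^1$. For focusing data of large mass we do not determine the size of $\Sigma$.
\end{enumerate}

Measures attached to higher conservation laws were introduced by Zhidkov \cite{Zh}. Almost invariance was developed for Benjamin--Ono in \cite{TV,DTV}, and used for derivative NLS in \cite{GLV} and for complex mKdV in \cite{KNPSV,LPSV}. Chapouto and Forlano \cite{CF} use non-polynomial conservation laws for KdV and mKdV. All of these works are one-dimensional. For elliptic NLS in higher dimensions, $\mu_s$ is quasi-invariant for suitable $s$ \cite{ST,ToV}, and cancellations between paired terms also play a role in \cite{ST}. Those results use modified energies that are not conserved, and they do not produce invariant measures.

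\subsection{Organization of the paper}
Section \ref{sec2} introduces the truncated flow and the conserved actions, and proves Theorem \ref{det}. Section \ref{sec3} builds a coercive energy from the actions, exhibits the cancellations and constructs the densities. Section \ref{sec4} proves almost invariance, and Section \ref{sec5} proves Theorem \ref{main}.

\subsection{Notation}
\begin{itemize}
\item Integrals on $\T^2$ are normalized. Frequencies lie in the dual lattice $\Lambda^*\subset\C$ and are treated as complex numbers. We put $e_n(x)=e^{in\cdot x}$, $\jb n=(1+|n|^2)^{1/2}$ and $\kappa=\frac14\min_{k\ne0}|k|$.
\item $D=\partial_1+i\partial_2$, $\bar D=\partial_1-i\partial_2$ and $\D=-iD$, so that $\D e_n=ne_n$.
\item $\Pi_N$ is the projection onto $|n|\le N$, and $\Pi_{>N}=1-\Pi_N$.
\item $B_R$ is the open ball of radius $R$ in $X^\sigma$. For sequences, $\|\cdot\|$ is the $\ell^2$ norm.
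\item Constants may depend on $\Lambda$ and on the exponents. We often use
\begin{equation}\label{conv}
\jb\cdot^{-r}*\jb\cdot^{-r}\le C\jb\cdot^{-r}\qquad(r>2).
\end{equation}
\end{itemize}

\section{Finite dimensional approximation, actions, and proof of Theorem \ref{det}}\label{sec2}

\subsection{The truncated flow}
Let $\Phi_N(t)$ be the flow of
\[
\partial_tq=i\Box q+\Pi_N\NN(\Pi_Nq).
\]
Each high mode rotates. The low modes solve a Hamiltonian ODE that conserves the mass. Hence $\Phi_N$ is global and preserves Lebesgue measure on the range of $\Pi_N$.

\begin{lemma}\label{local}
Let $\sigma>2$ and $R>0$. There is $\tau>0$ such that, for $|t|\le\tau$, the maps $\Phi(t)$ and $\Phi_N(t)$ are continuous on $B_{2R}$ and send $B_R$ into $B_{2R}$. Moreover $\Phi_N(t)q\to\Phi(t)q$ in $X^\sigma$ for $q\in B_{2R}$. A solution with smooth datum is smooth on its maximal interval of existence.
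\end{lemma}

\begin{proof}
By \eqref{conv}, $X^\sigma$ is an algebra. The multiplier $\Box\Delta^{-1}$ is bounded on it, and $e^{it\Box}$ is a strongly continuous group of isometries. So Picard iteration applies uniformly in $N$. Convergence follows from Gronwall's lemma, since $\Pi_{>N}\to0$ uniformly on compact sets. Smoothness follows from $\|\NN(q)\|_{\sigma'}\le C\|q\|_\sigma^2\|q\|_{\sigma'}$ for $\sigma'>\sigma$.
\end{proof}

\subsection{The Floquet spectrum}
For $q\in L^2$, $n\in\Lambda^*$ and $\beta\in\C$ consider the real-linear operator
\[
\LL w=(\D+\beta)w-qe_{-n}\bar w .
\]
Let $\Gamma_n(q)$ be the set of $\beta$ with $|\beta|\le\kappa$ for which $\LL w=0$ has a nonzero solution $w\in H^{1/2}(\T^2)$.

\begin{lemma}\label{iso}
Along a smooth solution of \eqref{DS} with $\nu=1$, every set $\Gamma_n(q(t))$ is constant.
\end{lemma}

\begin{proof}
On $\R^2$ put $L\psi=D\psi-q\bar\psi$, $A=-i\bar D^2\Delta^{-1}|q|^2$ and
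\begin{align*}
P\psi&=\tfrac i2\big(\bar D^2\psi-qD\bar\psi+(Dq)\bar\psi\big)+A\psi,\\
\tilde P\psi&=\tfrac i2\big(\bar D^2\psi+q\bar D\bar\psi+2(\bar Dq)\bar\psi\big)+A\psi .
\end{align*}
Expanding gives
\[
(LP-\tilde PL)\psi=(i\bar D|q|^2+DA)\psi+\big(i\Box q+(A-\bar A)q\big)\bar\psi=(\partial_tq)\bar\psi,
\]
that is, $\partial_tL=\tilde PL-LP$. Let $\zeta=\xi\cdot x+\frac i2n\cdot x-\frac{i\pi}4$, where $\xi\in\R^2\simeq\C$ is defined by $\beta=\frac n2-i\xi$. Then $\LL=-ie^{-\zeta}Le^\zeta$, and $e^{\bar\zeta-\zeta}=ie_{-n}$ is periodic. Thus $\partial_t\LL=P_1\LL-\LL P_2$, where $P_1,P_2$ are real-linear second order operators with smooth periodic coefficients.

Use the real inner product of $L^2$, and let $\theta(t)=\min_{\|w\|_{L^2}=1}\|\LL w\|_{L^2}^2$. This function is locally Lipschitz. A minimizer $w$ and $y=\LL w$ satisfy $\LL^*\LL w=\theta w$ and $\LL\LL^*y=\theta y$. By ellipticity, $\|w\|_{H^2}\le C$ and $\|y\|_{H^2}\le C\theta^{1/2}$, locally uniformly in $t$. Wherever $\theta$ is differentiable,
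\[
\theta'=2\langle(\partial_t\LL)w,y\rangle=2\langle P_1y,y\rangle-2\theta\langle P_2w,w\rangle .
\]
So $|\theta'|\le C\theta$, and $\theta$ vanishes either always or never.
\end{proof}

\begin{lemma}\label{weak}
Let $q_j$ be smooth, $q_j\rightharpoonup q$ in $L^2$, $\beta_j\in\Gamma_n(q_j)$ and $\beta_j\to\beta$. Then $\beta\in\Gamma_n(q)$.
\end{lemma}

\begin{proof}
The corresponding kernel elements $w_j$ are smooth. They satisfy $\D w_j=V_jw_j$ with $|V_j|\le|q_j|+\kappa$. Let $f_j$ have mean zero and solve $\D f_j=V_j-\hat V_j(0)$. Then $f_j$ is bounded in $H^1$, and
\[
\D(e^{-f_j}w_j)=\hat V_j(0)\,e^{-f_j}w_j .
\]
Hence $w_j=c_je_{m_j}e^{f_j}$, where $m_j=\hat V_j(0)\in\Lambda^*$ is bounded. We may normalize $|c_j|=1$.

Along a subsequence $m_j=m$, $c_j\to c$ and $f_j\to f$ almost everywhere. By Trudinger's inequality $e^{f_j}$ is bounded in every $L^p$. So $w_j\to w=ce_me^f\ne0$ in $L^4$, and the equation passes to the limit. Finally $\D w\in L^{4/3}$, which gives $w\in H^{1/2}$.
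\end{proof}

\subsection{The actions}
Given $n$ and $k_1,\dots,k_j\ne0$, put $k_0=k_{j+1}=0$ and $m_i=n+k_i+k_{i+1}$ for $0\le i\le j$. Any $j$ of the $m_i$ determine the $k_i$, and
\begin{equation}\label{alt}
n=m_0-m_1+\dots+m_j\qquad\text{if $j$ is even}.
\end{equation}
To treat both signs at once we use a sequence $z\in\ell^2$ in place of $\ol{\hat q}$, and a variable $\alpha$ in place of $\bar\beta$. Define $S_0=\hat q(n)$ and
\[
S_j=\sum_{k_1,\dots,k_j\ne0}\frac{\hat q(m_0)z(m_1)\hat q(m_2)\cdots}{(\bar k_1+\alpha)(k_2+\beta)(\bar k_3+\alpha)\cdots},\qquad
a_n=\sum_{j\text{ odd}}S_j,\qquad b_n=\sum_{j\text{ even}}S_j ,
\]
with $j+1$ factors in the numerator and $j$ in the denominator. Define $\tilde a_n,\tilde b_n$ by exchanging $\hat q$ with $z$ and $k_i+\beta$ with $\bar k_i+\alpha$.

For nonnegative sequences put
\[
\B_j(u_0,\dots,u_j)=\sum_{k_1,\dots,k_j\ne0}\prod_{i=0}^ju_i(m_i)\prod_{i=1}^j\frac2{|k_i|},\qquad \B_j[u]=\B_j(u,\dots,u).
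\]
If $|\alpha|,|\beta|\le2\kappa$ and $u=\max(|\hat q|,|z|)$, then $|S_j|\le\B_j[u]$. For $j\ge1$ we have $\B_j[u]=\langle v_n,A_n^{j-1}v_n\rangle$ in $\ell^2(\Lambda^*\setminus0)$, where
\[
v_n[u](k)=\frac{\sqrt2\,u(n+k)}{|k|^{1/2}},\qquad A_n[u](k,k')=\frac{2u(n+k+k')}{|k|^{1/2}|k'|^{1/2}} .
\]
Finally, let $\phi_n[u]=\sum_{k\ne0}|k|^{-1}u(n+k)e_k$ and $\gamma_n[u]=\|\phi_n[u]\|_{L^4}$.

\begin{lemma}\label{multi}
{\rm(a)} $\|A_n[u]\|+\|v_n[u]\|\le C\|u\|$. The left side tends to $0$ as $|n|\to\infty$, uniformly for $u$ in a precompact subset of $\ell^2$.

{\rm(b)} $\|(\gamma_n[u])_n\|_{\ell^4}\le C\|u\|$.

{\rm(c)} $\B_2(u_0,u_1,u_2)\le C\gamma_n[u_0]\gamma_n[u_2]\|u_1\|$, and for $j\ge3$
\[
\B_j(u_0,\dots,u_j)\le C\gamma_n[u_0]\gamma_n[u_j]\|u_1\|\|u_{j-1}\|\prod_{i=2}^{j-2}\|A_n[u_i]\| .
\]
\end{lemma}

\begin{proof}
(a) The bound follows from H\"older's inequality and $H^{1/2}\subset L^4$. The decay is clear for finitely supported $u$, and follows in general by approximation.

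(b) We argue as in \cite{NRT}. Let $f=\sum u(m)e_m$, and let $M$ denote the maximal operator on $\Lambda^*$ or on $\R^2$. Split the sum defining $\phi_n$ smoothly at $|k|\sim K$, for any $K>0$. The low part is at most $CK\,Mu(n)$. The high part is the convolution on $\R^2$ of $e_{-n}f$ with a kernel bounded by $C|x|^{-1}(1+K|x|)^{-2}$, so it is at most $CK^{-1}Mf(x)$. Optimizing in $K$ gives $|\phi_n(x)|^4\le CMu(n)^2Mf(x)^2$. Now integrate, sum, and use the maximal theorem.

(c) For $j=2$ use $\|\phi_n[u_0]\phi_n[u_2]\|_{L^2}\le\gamma_n[u_0]\gamma_n[u_2]$. For $j\ge3$ put
\[
y(k_2)=|k_2|^{-1/2}\sum_{k_1\ne0}u_1(n+k_1+k_2)\frac{u_0(n+k_1)}{|k_1|}.
\]
Since $L^2\cdot L^4\subset L^{4/3}\subset H^{-1/2}$, we have $\|y\|\le C\|u_1\|\gamma_n[u_0]$. Define $y'$ in the same way from $u_{j-1}$ and $u_j$. Then $\B_j=8\langle y,A_n[u_2]\cdots A_n[u_{j-2}]y'\rangle$.
\end{proof}

Let $\G_n$ be the open convex set of pairs $(q,z)$ for which $u=\max(|\hat q|,|z|)$ satisfies
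\[
\|A_n[u]\|<\tfrac14,\qquad u(n)+\|v_n[u]\|^2<\kappa/200 .
\]
A precompact set lies in $\G_n$ for all large $|n|$. A small ball about $0$ lies in every $\G_n$.

On $\G_n$ we have $\sum_j\B_j[u]\le\kappa/100$. By Cauchy's estimates, for each $\vartheta\in\R$ the system
\begin{equation}\label{curve}
\beta=a_n+e^{i\vartheta}b_n,\qquad\alpha=\tilde a_n+e^{-i\vartheta}\tilde b_n
\end{equation}
is a fixed point equation for a contraction of $\{|\beta|,|\alpha|\le\kappa\}$, with constant $1/50$ in the maximum norm. Its solution $(\beta(\vartheta),\alpha(\vartheta))$ is smooth in $\vartheta$ and holomorphic in $(q,z)$. We define
\[
I_n(q,z)=\frac1{2\pi i}\int_0^{2\pi}\alpha(\vartheta)\beta'(\vartheta)\,d\vartheta,\qquad J_n(q)=\nu\re I_n(q,\nu\ol{\hat q}).
\]
Let $(\beta_n^*,\alpha_n^*)$ be the fixed point of $(a_n,\tilde a_n)$, and let $b_n^*,\tilde b_n^*$ be the values of $b_n,\tilde b_n$ there.

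\begin{prop}\label{actions}
Let $z=\nu\ol{\hat q}$ and $(q,z)\in\G_n$.
\begin{enumerate}
\item[(a)] $\frac12|b_n^*|^2\le J_n(q)\le2|b_n^*|^2$.
\item[(b)] If $\nu=1$, then $\Gamma_n(q)=\{\beta(\vartheta):\vartheta\in\R\}$, and $\pi J_n(q)$ is the area enclosed by this set.
\item[(c)] If $q$ is smooth, then $dJ_n(q)[i\Box q+\NN(q)]=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) When $\alpha=\bar\beta$ we have $\tilde a_n=\bar a_n$ and $\tilde b_n=\nu\bar b_n$. So $\alpha_n^*=\ol{\beta_n^*}$ and $b_n^*\tilde b_n^*=\nu|b_n^*|^2$. By \eqref{curve} and its derivative in $\vartheta$, the quantities $\alpha(\vartheta)-\alpha_n^*$ and $\beta'(\vartheta)$ differ from $e^{-i\vartheta}\tilde b_n^*$ and $ie^{i\vartheta}b_n^*$ by at most $|b_n^*|/10$. This gives (a).

(b) Here $\alpha(\vartheta)=\ol{\beta(\vartheta)}$ by uniqueness. The equation $\LL w=0$ reads
\[
(k+\beta)\hat w(k)=\sum_{k'}\hat q(n+k+k')\ol{\hat w(k')}.
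\]
Since $\|A_n\|<1/4$, the equations with $k\ne0$ determine $w\in H^{1/2}$ from $c=\hat w(0)$ by a Neumann series. The equation with $k=0$ then becomes $\beta c=a_nc+b_n\bar c$. It has a solution $c\ne0$ exactly when $\beta=\beta(\vartheta)$ for some $\vartheta$.

If two distinct angles give the same point, then $b_n$ vanishes there and $\beta(\vartheta)$ is constant. So $\Gamma_n(q)$ is a point or a Jordan curve. Green's formula and (a) identify the area.

(c) For $\nu=1$ this follows from (b) and Lemma \ref{iso}. Now replace $\ol{\hat q}$ by $z$ in the defocusing equation and in its complex conjugate. This gives a holomorphic vector field $V(q,z)$, whose restriction to $z=\nu\ol{\hat q}$ is \eqref{DS} with sign $\nu$. On the pairs in $\G_n$ with Fourier support in a fixed finite set, $dI_n[V]$ is holomorphic and vanishes for $z=\ol{\hat q}$. Hence it vanishes identically. The claim follows by density.
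\end{proof}

\begin{lemma}\label{mass}
Let $q\in L^2$, and let $\beta_n\in\Gamma_n(q)$ for all large $|n|$. Then the average of $\bar n\beta_n$ over $N<|n|\le2N$ tends to $-\|q\|_{L^2}^2$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By Proposition \ref{actions}(b) and Lemma \ref{multi},
\[
\beta_n=\sum_{m\ne n}\frac{|\hat q(m)|^2}{\ol{m-n+\beta_n}}+r_n,\qquad|r_n|\le|\hat q(n)|+C\gamma_n[|\hat q|]^2 .
\]
Thus $(r_n)\in\ell^2$, and the average of $\bar nr_n$ tends to $0$ by Cauchy--Schwarz. The average of $\mathbf 1_{n\ne m}\,\bar n/\ol{(m-n+\beta_n)}$ is bounded uniformly in $m$ and $N$, and tends to $-1$ for fixed $m$. We conclude by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{det}}
By Lemma \ref{local} and approximation, it suffices to bound smooth maximal solutions with $\|q(0)\|_\sigma\le R$. Let $\mathcal K$ be the set of all their values. In the focusing case we also impose $\|q(0)\|_{L^2}\le m_0$.

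\emph{Step 1: if $\nu=1$, then $\mathcal K$ is precompact in $L^2$.} Take a sequence $q_j(t_j)$ in $\mathcal K$. We may assume that $q_j(0)\to q^0$ and $q_j(t_j)\rightharpoonup q^*$ in $L^2$. For each large $n$, the sets $\Gamma_n(q_j(0))=\Gamma_n(q_j(t_j))$ are nonempty. So Lemma \ref{weak} provides $\beta_n\in\Gamma_n(q^0)\cap\Gamma_n(q^*)$. By Lemma \ref{mass} and conservation of mass,
\[
\|q^*\|_{L^2}=\|q^0\|_{L^2}=\lim\|q_j(t_j)\|_{L^2}.
\]
Hence the convergence is strong.

\emph{Step 2: a Sobolev bound.} For $N$ large, Proposition \ref{actions} applies on $\mathcal K$ to all $|n|>N$. This follows from Step 1 if $\nu=1$, and from the smallness of $m_0$ if $\nu=-1$. Therefore
\begin{equation}\label{bb}
|b_n^*(q(t))|\le2|b_n^*(q(0))|,\qquad|n|>N .
\end{equation}
Fix $r\in(1,\sigma-1)$. For $q\in\mathcal K$ put $u=|\hat q|$ and $U=\jb\cdot^ru$. By \eqref{alt}, for even $j\ge2$,
\[
\jb n^r\B_j[u]\le(j+1)^r\sum_{l=0}^j\B_j(u,\dots,U,\dots,u),
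\]
with $U$ in position $l$. At least one of the two end entries is $u$. By Lemma \ref{multi}, each term on the right has norm in $\ell^2(|n|>N)$ at most
\[
C4^{-j}\|\gamma_n[u]\|_{\ell^4(|n|>N)}\|U\|,
\]
where $C$ depends only on a bound for $\|u\|$. By Lemma \ref{multi}(b), the $\ell^4$ norm is uniformly small if $\mathcal K$ is precompact and $N$ is large, or if $m_0$ is small. So we can arrange that
\[
\|\jb n^r(b_n^*-\hat q(n))\|_{\ell^2(|n|>N)}\le\tfrac12\|q\|_{H^r}\qquad\text{on }\mathcal K .
\]
With \eqref{bb} this gives $\frac12\|q(t)\|_{H^r}\le C_N\|q(0)\|_{L^2}+3\|q(0)\|_{H^r}\le C(R)$.

\emph{Step 3: the bound in $X^\sigma$.} By Step 2, $\sum\jb m^\theta u(m)\le C(R)$ on $\mathcal K$ for some $\theta\in(0,1)$. Since $|n|\le|m_i|+|k_i|+|k_{i+1}|$, we have
\[
|k_i|^{-1}|k_{i+1}|^{-1}\le C\jb{m_i}^\theta|n|^{-\theta},
\]
where a factor with $k_0$ or $k_{j+1}$ is omitted. Let $j$ be even and let $m_l$ be the largest frequency. Apply this inequality to all $i$ of parity opposite to $l$. There are at least $j/2$ such indices, and they use each of $k_1,\dots,k_j$ once. Summing over the $m_i$ with $i\ne l$ gives
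\[
\jb n^\sigma\B_j[u]\le C(R)^j|n|^{-\theta j/2}\|q\|_\sigma .
\]
After increasing $N$, we get $\jb n^\sigma|b_n^*-\hat q(n)|\le\frac12\|q\|_\sigma$ for $|n|>N$. As in Step 2, \eqref{bb} yields $\|q(t)\|_\sigma\le C(R)$. \qed

\section{Pairings and weighted Gaussian measures}\label{sec3}

From now on $s>2$ and $R>0$ are fixed, and constants may depend on them. We set
\[
\delta=\min\Big\{\frac12,\frac{s-2}3\Big\},\quad0<\eps\le\frac\delta{10},\quad\sigma=s-\eps,\quad r=s-4\eps,\quad\lambda_n=\jb n^{2s}.
\]
Note that $r-2\delta>2$ and $2(s-r)<\delta$. Let $\mathcal U$ be the ball of radius $3R$ in $X^r\times X^r$, where $z$ is measured like $\hat q$. Fix $N_0$ large, so that in particular $\mathcal U\subset\G_n$ for $|n|>N_0$. Our energy is
\[
E(q)=\sum_{|n|>N_0}\lambda_nJ_n(q).
\]

\subsection{The structure of the energy}
Write $|F|_1$ for the $C^1$ norm of $F$ on the ball of radius $2R$ in $X^r$.

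\begin{prop}\label{structure}
For trigonometric polynomials with $\|q\|_r<2R$, the series $E(q)$ converges and can be differentiated termwise in the direction of any trigonometric polynomial. Moreover
\begin{equation}\label{E}
E(q)=\|q\|_{H^s}^2+\re\sum_\iota c_\iota(q)Y_\iota(q)+\RR(q),
\end{equation}
where $\iota$ ranges over a countable set and the following hold.
\begin{enumerate}
\item[(a)] There are $L_\iota\ge1$ such that $|\RR|_1+\sum_\iota L_\iota^\delta|c_\iota|_1<\infty$.
\item[(b)] Each $Y_\iota$ has one of the forms
\[
\sum_{|n|\ge2L_\iota}\lambda_n\omega_\iota(n)\hat q(n+k_\iota)\ol{\hat q(n)},\qquad\sum_{|n|\ge2L_\iota}\lambda_n\omega_\iota(n)\hat q(-n-k_\iota)\hat q(n),
\]
with $|k_\iota|\le L_\iota$ and $|\omega_\iota(n)|\le C|n|^{-2}$.
\item[(c)] If $Y_\iota$ has the first form and $k_\iota=0$, then $\omega_\iota(n)=n^{-2}$ or $\omega_\iota(n)=\bar n^{-2}$.
\end{enumerate}
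\end{prop}

Item (c) is the essential point. A diagonal term with symbol $|n|^{-2}$ would diverge logarithmically for $\mu_s$-almost every $q$. Such terms do occur in the proof, and they cancel.

\begin{proof}
In this proof $O(M)$ denotes a holomorphic function of $(q,z)\in\mathcal U$ bounded by $CM$. We write the formulas for $z=\ol{\hat q}$. Conjugates and real parts stand for their holomorphic extensions. All estimates use absolute values or Cauchy's inequalities, so they hold on $\mathcal U$.

\emph{Step 1: size and localization.} Let $u=\jb\cdot^{-r}$. We claim that, for $j\ge1$,
\begin{equation}\label{size}
\B_{2j-1}[u]\le C^j|n|^{-j},\qquad\B_{2j}[u]\le C^j|n|^{-r-j}.
\end{equation}
Put $Tf(k)=\sum_{k'\ne0}2|k'|^{-1}u(n+k+k')f(k')$ and $f_0(k)=u(n+k)$, so that $\B_j[u]=T^jf_0(0)$.

In $Tf_0(k)$, the terms with $|k'|\ge|n|/2$ contribute at most $Cu(k)/|n|$, by \eqref{conv}. The other terms contribute at most
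\[
C|n|^{-r}\sum_{0<|k'|<|n|/2}\frac{u(n+k+k')}{|k'|}.
\]
The last sum is at most $C\jb{n+k}^{-1}$, and at most $C|n|u(k)$ when $|k|>4|n|$. Hence
\[
Tf_0(k)\le Cu(k)\big(|n|^{-1}+\jb{n+k}^{-1}\big).
\]
Since $|k'|\jb{n+k'}\ge c|n|$, a second use of \eqref{conv} gives $T^2f_0\le C|n|^{-1}f_0$. This proves \eqref{size}.

The same bounds hold with $r-2\delta$ in place of $r$. Call $m_i$ \emph{large} if $|m_i|>|n|^{1/2}$. Writing $u=\jb\cdot^{-2\delta}\jb\cdot^{-r+2\delta}$ and using \eqref{alt}, we see that the following terms obey \eqref{size} with an extra factor $|n|^{-\delta}$:
\begin{itemize}
\item the terms of $\B_1$ and $\B_3$ with at least one large frequency;
\item the terms of $\B_2$ and $\B_4$ with at least two large frequencies.
\end{itemize}
In all other terms of these four sums, each $k_i$ lies within $C|n|^{1/2}$ of $0$ or of $-n$. In the second case we may replace it by $-n$ in the denominator, with relative error at most $C|n|^{-1/2}$. The same applies to derivatives in $\alpha$ and $\beta$.

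\emph{Step 2: expansion of $I_n$.} Write $S_j(0)$ for the value at $\alpha=\beta=0$. By Step 1,
\[
\beta_n^*=-\|q\|_{L^2}^2/\bar n+O(|n|^{-1-\delta}).
\]
At the fixed point, $\partial_\alpha a_n=O(|n|^{-2})$ by direct inspection of $S_1$ and by \eqref{size}. Since $S_1$ does not depend on $\beta$,
\[
\partial_\beta a_n=\partial_\beta S_3(0)+O(|n|^{-3})=c\,\bar n^{-2}+O(|n|^{-2-\delta}),
\]
where $c=O(1)$ is independent of $n$. Here we used that $k_1,k_3\approx-n$ in the main part of $S_3$.

Let $\mathbf A$ be the Jacobian matrix of $(a_n,\tilde a_n)$ at the fixed point. The function $b_n$ and its derivatives are $O(|n|^{-r})$. So \eqref{curve} gives
\[
(\beta(\vartheta)-\beta_n^*,\alpha(\vartheta)-\alpha_n^*)=(1-\mathbf A)^{-1}(e^{i\vartheta}b_n^*,e^{-i\vartheta}\tilde b_n^*)+O(|n|^{-2r}),
\]
and the same holds after differentiation in $\vartheta$. Consequently
\begin{equation}\label{I1}
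I_n=\frac{|b_n^*|^2}{\det(1-\mathbf A)}+O(|n|^{-3r})=|b_n^*|^2\big(1+2\re(c\,\bar n^{-2})\big)+O(|n|^{-2r-2-\delta}).
\end{equation}
By \eqref{size} and Cauchy's estimates,
\[
b_n^*=\hat q(n)+S_2(0)+\beta_n^*\partial_\beta S_2(0)+\alpha_n^*\partial_\alpha S_2(0)+S_4(0)+O(|n|^{-r-3}).
\]
We sort the terms by the position $l$ of the single large frequency. Define $g$ by $\hat g(0)=0$ and $\hat g(k)=\wh{|q|^2}(k)/\bar k$. Then $\bar g$ has coefficients $-\wh{|q|^2}(k)/k$. The leading contributions are as follows.
\[
\begin{array}{c|c|c|c}
\text{term}&l&k_i\text{ close to }-n&\text{contribution}\\ \hline
S_2(0)&0&k_2&n^{-1}\wh{qg}(n)\\
S_2(0)&2&k_1&-\bar n^{-1}\wh{q\bar g}(n)\\
\alpha_n^*\partial_\alpha S_2(0)&0&k_2&n^{-2}\wh{qh}(n)\\
\beta_n^*\partial_\beta S_2(0)&2&k_1&\bar n^{-2}\wh{qh}(n)\\
S_4(0)&0&k_2,k_4&n^{-2}\wh{qh}(n)\\
S_4(0)&4&k_1,k_3&\bar n^{-2}\wh{qh}(n)\\
S_4(0)&2&k_1,k_4&-|n|^{-2}\wh{q|g|^2}(n)
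\end{array}
\]
Here $h$ varies from line to line. It is independent of $n$ and satisfies $\hat h(k)=O(\jb k^{-r-1})$, as does $g$. Indeed, summing over two adjacent small frequencies produces
\[
\varrho(k)=\sum_m\hat q(m)\ol{\hat q(m+k)}=\wh{|q|^2}(-k)=O(\jb k^{-r}),
\]
and the denominators supply the extra power. For example, the first, fifth and last lines are
\begin{gather*}
-\frac1n\sum_{k_1}\hat q(n+k_1)\frac{\varrho(k_1)}{\bar k_1},\qquad
\frac1{n^2}\sum_{k_1,k_3}\hat q(n+k_1)\frac{\varrho(k_1-k_3)\varrho(k_3)}{\bar k_1\bar k_3},\\
\frac1{|n|^2}\sum_{k_2,k_3}\hat q(n+k_2+k_3)\frac{\varrho(k_2)\varrho(k_3)}{k_2\bar k_3}.
\end{gather*}
Every position $l$ not in the table gives a further factor $|n|^{-1}$.

In the table we have also dropped the restriction that the remaining frequencies be small. The resulting error gains $|n|^{-\delta}$. For the part containing $\hat q(n+k)$ with $|k|\le|n|/2$, this follows from $\sum\jb m^{2\delta}u(m)<\infty$. For $|k|>|n|/2$ it follows from the bound $\jb k^{-r-1}$ on the coefficient.

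We insert this into \eqref{I1}, keeping $S_2(0)$ exact in its product with $\ol{\hat q(n)}$:
\begin{equation}\label{I2}
\begin{split}
I_n={}&|\hat q(n)|^2+2\re\big(\ol{\hat q(n)}S_2(0)\big)\\
&+\Big|\frac{\wh{qg}(n)}n-\frac{\wh{q\bar g}(n)}{\bar n}\Big|^2-\frac2{|n|^2}\re\big(\ol{\hat q(n)}\,\wh{q|g|^2}(n)\big)\\
&+\re\Big(\ol{\hat q(n)}\Big[\frac{\wh{qh_1}(n)}{n^2}+\frac{\wh{qh_2}(n)}{\bar n^2}\Big]\Big)+O(|n|^{-2r-2-\delta}).
\end{split}
\end{equation}
The functions $h_1,h_2$ have the same properties as $h$. After multiplication by $\lambda_n$, the errors sum to $O(1)$. The explicit terms vanish for large $n$ when $q$ and $z$ have Fourier support in a fixed finite set. This proves convergence and justifies termwise differentiation.

\emph{Step 3: cancellation of the sextic pairings.} Let $\Omega(n)$ be $\lambda_n\mathbf 1_{|n|>N_0}$ times $|n|^{-2}$ or $n^{-2}$. For $f,f'\in\{g,\bar g\}$ we claim that
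\begin{equation}\label{comm}
\sum_n\Omega(n)\wh{qf}(n)\ol{\wh{qf'}(n)}=\sum_n\Omega(n)\wh{qf\ol{f'}}(n)\ol{\hat q(n)}+O(1).
\end{equation}
The difference of the two sums is
\[
\sum_{n,m}(\Omega(n)-\Omega(m))\,\wh{qf}(n)\,\ol{\wh{f'}(n-m)}\;\ol{\hat q(m)} .
\]
We have $|\Omega(n)-\Omega(m)|\le C\jb{n-m}(\jb n+\jb m)^{2s-3}$. By \eqref{conv}, the difference is bounded by $C\sum\jb n^{2s-3-2r}<\infty$, which proves \eqref{comm}.

The square in \eqref{I2} equals
\[
|n|^{-2}\big(|\wh{qg}(n)|^2+|\wh{q\bar g}(n)|^2\big)-2\re\big(n^{-2}\wh{qg}(n)\ol{\wh{q\bar g}(n)}\big).
\]
Multiply by $\lambda_n$, sum, and apply \eqref{comm}. The first part cancels the other term on the second line of \eqref{I2}, up to $O(1)$. The second part only replaces $h_1$ by $h_1-2g^2$.

In the third line of \eqref{I2}, expand $\wh{qh_i}(n)=\sum_k\hat h_i(-k)\hat q(n+k)$. The terms with $|n|<2\jb k$ contribute $O(1)$, since $\sum\jb n^{2s-3-2r}<\infty$. The rest has the form required in \eqref{E}, with $c_\iota=\hat h_i(-k)$ and $L_\iota=\jb k$, and it satisfies (c). Restoring the modes $|n|\le N_0$, here and in the first line of \eqref{I2}, costs $O(1)$.

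\emph{Step 4: the quartic term.} It remains to treat $Q=2\re\sum_n\lambda_n\ol{\hat q(n)}S_2(0)$. Put
\[
Z=\ol{\hat q(n)}\hat q(n+k)\ol{\hat q(n+k+k')}\hat q(n+k').
\]
Symmetrizing in $k,k'$ replaces the kernel $1/(\bar kk')$ by its real part. The substitution $(n,k,k')\mapsto(n+k,-k,k')$ conjugates $Z$ and changes the sign of the kernel. The same is true with the roles of $k$ and $k'$ exchanged. Hence
\[
Q=\frac12\sum_n\sum_{k,k'\ne0}\re\Big(\frac1{\bar kk'}\Big)\big(\lambda_n-\lambda_{n+k}-\lambda_{n+k'}+\lambda_{n+k+k'}\big)\re Z .
\]
By the mean value theorem, applied twice, the coefficient of $\re Z$ is at most $CK^{2s-2}$. Here $K$ is the largest of the four weights $\jb n,\jb{n+k},\jb{n+k'},\jb{n+k+k'}$.

Let $m,m'$ be the two smallest frequencies, and put $L=\jb m+\jb{m'}$. Consider first the terms in which the other two frequencies both have modulus at least $3L$. Group them by the values and positions of $m$ and $m'$, and let $c_\iota$ be the product of the two corresponding factors. Then (a) holds, because $\sum L^\delta u(m)u(m')<\infty$. Item (b) holds as well, after conjugating if necessary. The diagonal case in (c) does not occur, because $k,k'\ne0$.

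In the remaining terms three frequencies are comparable to $K$. Their sum is bounded by $C\sum_{K\text{ dyadic}}K^{2s-2}K^{4-3r}<\infty$, so it is $O(1)$.

Finally, put $z=\nu\ol{\hat q}$, multiply by $\nu$ and take real parts. This gives \eqref{E} for both signs. Cauchy's estimates on $\mathcal U$ turn the uniform bounds into the $C^1$ bounds in (a).
\end{proof}

We record a direct consequence of (b). If $v=\Pi_Nv\in B_{2R}$, then
\begin{equation}\label{Ydet}
|Y_\iota(v)|\le C\sum_{0<|n|\le N}|n|^{2\eps-2}\le CN^{2\eps}.
\end{equation}

\subsection{Weighted Gaussian measures}
On $B_{2R}$ define
\[
W_N(q)=E(\Pi_Nq)-\|\Pi_Nq\|_{H^s}^2 .
\]

\begin{prop}\label{density}
The functions $W_N$ converge in $\mu_s$-measure on $B_{2R}$ to a finite function $W$. For every $p<\infty$,
\[
\sup_N\int_{B_{2R}}e^{p|W_N|}\,d\mu_s<\infty .
\]
Consequently $e^{\pm W_N}\to e^{\pm W}$ in $L^p(B_{2R},\mu_s)$.
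\end{prop}

\begin{proof}
Let $N\ge M\ge1$. The difference $Y_\iota(\Pi_Nq)-Y_\iota(\Pi_Mq)$ is a sum over $|n|\ge2M/3$ of the variables $g_{n+k_\iota}\bar g_n$, or of the variables $g_{-n-k_\iota}g_n$. Its coefficients are bounded by $C|n|^{-2}$.

Outside case (c), these variables are centered, and each is orthogonal to all but at most one of the others. In case (c) we write $|g_n|^2=(|g_n|^2-1)+1$ and use
\[
\Big|\sum_{M<|n|\le N}n^{-2}\Big|\le\frac CM .
\]
To see this, compare the sum with the integral of $\xi^{-2}$ over the annulus, which vanishes. The interior cells give an error at most $C\sum_{|n|>M}|n|^{-3}$, and the boundary cells an error at most $C/M$.

In all cases the difference has $L^2(\mu_s)$ norm at most $C/M$. It is a Gaussian polynomial of degree two, so by hypercontractivity \cite{J} its $L^p$ norm is at most $Cp/M$ for $p\ge2$. Thus
\[
Z_{M,N}=\sum_\iota|c_\iota|_1\,|Y_\iota(\Pi_Nq)-Y_\iota(\Pi_Mq)|
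\]
satisfies $\|Z_{M,N}\|_{L^p}\le Cp/M$. Therefore $\int e^{cMZ_{M,N}}d\mu_s\le2$ for some $c>0$.

On $B_{2R}$ we have $\|\Pi_Nq-\Pi_Mq\|_r\le CM^{-3\eps}$. Together with \eqref{E} and \eqref{Ydet}, this gives
\[
|W_M|\le CM^{2\eps},\qquad|W_N-W_M|\le CM^{-\eps}+Z_{M,N}.
\]
Convergence in measure follows. For the exponential bound, fix $M$ with $cM\ge p$.
\end{proof}

We now define finite measures on $B_{2R}$ by
\[
d\rho_{R,N}=e^{-W_N}d\mu_s,\qquad d\rho_R=e^{-W}d\mu_s .
\]
The measure $\rho_R$ is equivalent to $\mu_s$ on this ball.

\section{Almost invariance of $\rho_{R,N}$ along $\Phi_N(t)$}\label{sec4}

Let $\tau$ be the time given by Lemma \ref{local}.

\begin{prop}\label{almost}
Let $|t|\le\tau$, and let $F$ be a bounded Borel function vanishing outside $B_R$. Then
\[
\Big|\int F\circ\Phi_N(-t)\,d\rho_{R,N}-\int F\,d\rho_{R,N}\Big|\le CN^{-\eps}\sup|F| .
\]
\end{prop}

The proof rests on the following estimate. As in \cite{KNPSV}, the quadratic part of the energy drops out by orthogonality, and what remains is small thanks to the cancellations.

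\begin{lemma}\label{flux}
If $v=\Pi_Nv\in B_{2R}$ and $f=\Pi_{>N}\NN(v)$, then $|dE(v)[f]|\le CN^{-\eps}$.
\end{lemma}

\begin{proof}
We have $\|f\|_\sigma\le C$, hence $\|f\|_r\le CN^{-3\eps}$. Differentiate \eqref{E}. The first term contributes $0$, because $v$ and $f$ have disjoint Fourier supports. By Proposition \ref{structure}(a) and \eqref{Ydet},
\[
|d\RR(v)[f]|+\sum_\iota|dc_\iota(v)[f]|\,|Y_\iota(v)|\le CN^{-3\eps}N^{2\eps}.
\]
In each nonzero term of $dY_\iota(v)[f]$, exactly one of $|n|$ and $|n+k_\iota|$ exceeds $N$. Thus $\big||n|-N\big|\le L_\iota\le|n|/2$. This forces $|n|\sim N$ and $L_\iota\le N$, and it leaves at most $CNL_\iota$ values of $n$. Each term is at most $CN^{2\eps-2}$. Hence
\[
|dY_\iota(v)[f]|\le CL_\iota N^{2\eps-1}\le CL_\iota^\delta N^{2\eps-\delta}.
\]
Multiply by $|c_\iota|_1$, sum, and use $\delta\ge10\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{almost}]
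Let $q\in B_R$ and $v(t)=\Pi_N\Phi_N(t)q$. For $|t|\le\tau$ we have $v(t)\in B_{2R}$ and
\[
\partial_tv=i\Box v+\NN(v)-\Pi_{>N}\NN(v).
\]
By Proposition \ref{actions}(c), $dE(v)$ vanishes on $i\Box v+\NN(v)$. So Lemma \ref{flux} gives
\begin{equation}\label{drift}
|E(v(t))-E(v(0))|\le CN^{-\eps}.
\end{equation}
Up to a constant factor, $\rho_{R,N}$ is $e^{-E(\Pi_Nq)}$ times the product of Lebesgue measure on the low modes and the Gaussian law of the high modes. The flow $\Phi_N(t)$ preserves this product. Also $F\circ\Phi_N(-t)$ vanishes outside $B_{2R}$. A change of variables therefore gives
\[
\int F\circ\Phi_N(-t)\,d\rho_{R,N}=\int_{B_R}F(q)\,e^{E(v(0))-E(v(t))}\,d\rho_{R,N}(q).
\]
We conclude by \eqref{drift} and Proposition \ref{density}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

\subsection{Passage to the limit}
Let $F$ be bounded, continuous and zero outside $B_R$, and let $|t|\le\tau$. By Lemma \ref{local}, $F\circ\Phi_N(-t)\to F\circ\Phi(-t)$ pointwise on $B_{2R}$. Propositions \ref{density} and \ref{almost} give
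\[
\int F\circ\Phi(-t)\,d\rho_R=\int F\,d\rho_R .
\]
Such functions determine finite Borel measures on $B_R$. Hence $\rho_R(\Phi(t)A)=\rho_R(A)$ for all Borel sets $A\subset B_R$ and $|t|\le\tau$. By iteration, for any $t\in\R$,
\begin{equation}\label{inv}
\rho_R(\Phi(t)A)=\rho_R(A)\quad\text{if $\Phi(t')A\subset B_R$ for all $t'$ between $0$ and $t$}.
\end{equation}

Any Borel set on which $\Phi(t)$ is defined is a countable union of Borel sets to which \eqref{inv} applies, with $R\in\mathbb N$. Since $\rho_R$ is equivalent to $\mu_s$ on $B_{2R}$, item (iii) follows.

\subsection{Construction of the invariant measure}
By Lemma \ref{local}, the data whose solutions are global and stay in a given closed ball form a closed set. So $\Sigma_R$ is a Borel set, and it is invariant by definition. By \eqref{inv}, the measure $\rho_R|_{\Sigma_R}$ is invariant under every $\Phi(t)$. Its density is positive almost everywhere on $\Sigma_R$ and belongs to every $L^p(\mu_s)$, $p<\infty$.

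For $R\in\mathbb N$ choose $w_R>0$ so small that the density of $w_R\rho_R$ has norm at most $2^{-R}$ in $L^R(\mu_s)$. The measure
\[
\sum_{R\in\mathbb N}w_R\,\rho_R|_{\Sigma_R}
\]
is finite, invariant and equivalent to $\mu_s|_\Sigma$, and its density belongs to every $L^p(\mu_s)$, $p<\infty$. It is nonzero, because $\mu_s(\Sigma)>0$ by Theorem \ref{det}. Normalizing it proves (i).

Finally, let $A'=A\cap\Sigma_R$. Both $e^W$ and $e^{-W}$ belong to every $L^p(B_{2R},\mu_s)$. Two applications of H\"older's inequality, together with invariance, give
\[
\mu_s(\Phi(-t)A')\le C\rho_R(\Phi(-t)A')^{\sqrt\theta}=C\rho_R(A')^{\sqrt\theta}\le C\mu_s(A)^\theta,
\]
with $C$ independent of $t$. This is (ii). \qed

\end{document}
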